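# Local ergodicity without regular singularities, and without the Ansatz for cylindric billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** We remove the regularity hypothesis from the local ergodic theorem of Del Magno and Markarian. We need alignment only almost everywhere, and we lower the expansion threshold from 3 to 1. We also show that the Sinai–Chernov Ansatz can be replaced by an integrability condition on conditional densities, and we verify this condition for cylindric billiards. This gives a local ergodic theorem for these billiards in every dimension, with neither the Ansatz nor algebraicity. In particular, every toral billiard with disjoint, positively curved $C^3$ scatterers is Bernoulli.

## 1. Results

### 1.1. What was known

Local ergodic theorems for maps with singularities in arbitrary dimension are due to Sinai–Chernov [SC], Krámli–Simányi–Szász [KSS], Chernov [Ch] and Liverani–Wojtkowski [LW]. Del Magno and Markarian [DM, Theorem 3.1] allow a locally defined cone field. They assume an expansion coefficient $\sigma>3$ and four conditions:

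- **L1:** the singular sets of all iterates are regular;
- **L2:** these sets are aligned with the cones;
- **L3:** the Sinai–Chernov Ansatz;
- **L4:** a contraction bound.

The recent variant in [FH] modifies L3 and retains L1.

Regularity fails for dispersing billiards in dimension at least three. This was discovered in [BCST], where the theorem was recovered for algebraic scatterers. For smooth scatterers, ergodicity was proved under finite horizon and subexponential complexity [BBT], and the latter condition can fail [BT]. The preprint [Ba] treats typical, highly smooth tables with finite horizon. Weakening the conditions of the local ergodic theorem is Problem 1 in [Sz].

Chernov and Simányi [CS] removed the Ansatz for planar semi-dispersing billiards. A removal in all dimensions had been announced in [Si1], but the later paper [CS] treats higher dimensions as open. For hard balls the Ansatz was verified in [Si2]. Whether almost everywhere alignment suffices is left open in [HT]; such a principle is used in [Si3].

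### 1.2. Setting

We use the setting of [DM, Definition 1.3]. Thus $M$ is the interior of a compact $2d$-dimensional symplectic manifold with a Riemannian metric, and $\mu$ is the symplectic volume. The map
$$F:M\setminus S^+\to M\setminus S^-$$
is a $C^2$ symplectomorphism satisfying the Katok–Strelcyn conditions. The sets $S^\pm$ are finite unions of compact pieces of $C^2$ hypersurfaces, meeting only along their boundaries, which have codimension two.

Write $\mathcal H$ for $(2d-1)$-dimensional Hausdorff measure. On $S^\pm$, "almost every" refers to $\mathcal H$. Write $\mathcal N_t(E)$ for the $t$-neighbourhood of $E$. The points with singular past and singular future form the sets
$$S^-_\infty=\bigcup_{m\ge0}F^mS^-,\qquad S^+_\infty=\bigcup_{m\ge0}F^{-m}S^+ .$$
The *characteristic line* of a hyperplane is its symplectic orthogonal. Let $\ell(y)$ be that of $T_yS^\pm$.

Fix an open set $U$ on which $F^{-N}$ is defined. On $U\cup F^{-N}U$ fix a continuous invariant cone field $\mathcal C=\{Q\ge0\}$, given by two transverse Lagrangian fields. Put $\mathcal C'=\{Q\le0\}$. Assume
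$$\sigma_{\mathcal C}(D_yF^N)>1\qquad(y\in F^{-N}U).$$
By [LW, §§4, 6], these assumptions say that $Q$ does not decrease along orbits and that
$$Q(v)>Q^-(v):=Q(DF^{-N}v)\qquad(0\ne v\in TU).\tag{1}$$

We use the following standard facts and their stable versions; see [KS], [CH] and [DM, §2].

**(P1)** Almost every $x\in\bigcup_kF^kU$ has a local unstable manifold $V^u(x)$. This is a $C^2$ $d$-disc, depending measurably on $x$ and exponentially contracted in the past, with $F^{-1}V^u(x)\subset V^u(F^{-1}x)$. The *leaf* $W^u(x)$ is the component of $x$ in the immersed manifold $\bigcup_nF^nV^u(F^{-n}x)$. Leaves are equal or disjoint. Throughout $U\cup F^{-N}U$, unstable leaves are tangent to $\mathcal C$ and stable leaves to $\mathcal C'$.

**(P2)** Holonomies along the local manifolds of a Pesin block are absolutely continuous, with Jacobians bounded above and below. There is a measurable partition $\xi$ subordinate to unstable leaves, so almost every point has a leaf neighbourhood inside its atom. The conditional measures for the partitions $F^n\xi$ are normalized restrictions of $h\cdot\mathrm{vol}$. The *leaf density* $h$ is defined up to a constant on each leaf and is locally bounded away from $0$ and $\infty$.

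**(P3)** Every ergodic component of positive measure in $\bigcup_kF^kU$ is a union of $p<\infty$ cyclically permuted sets on which $F^p$ is Bernoulli. These are the *Bernoulli components*.

We discard null sets of leaves without comment.

### 1.3. The main theorem

**(Al) Alignment.** We have $\mathcal H(U\cap S^-_\infty\cap S^+_\infty)=0$. For almost every $y\in S^-$ whose forward orbit meets $U$, there is $k\ge0$ with $F^ky\in F^{-N}U$ and $DF^k\ell(y)\subset\mathcal C$. For almost every $y\in S^+$ whose backward orbit meets $U$, there is $k\ge0$ with $F^{-k}y\in U$ and $DF^{-k}\ell(y)\subset\mathcal C'$.

**(Co) Contraction.** There are $\beta,r>0$ such that $\|D_zF^{-j}|_{T_zW^u}\|\le\beta$ whenever $z\in U$ lies on an unstable leaf, $j\ge0$ and $F^{-j}z\in\mathcal N_r(S^-)$.

**(Ex) Expansion.** For almost every $y\in S^-$, every compact $K\subset U$ and every $\varepsilon>0$, there are $n\ge0$ and a neighbourhood $O$ of $y$ on which $F^n$ is defined, with the following property. If $z\in K$ lies on an unstable leaf, $j>n$ and $F^{-j}z\in O$, then $\|D_zF^{-j}|_{T_zW^u}\|\le\varepsilon$.

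**(Di) Integrable distortion.** Each point of $U$ has a neighbourhood $B$ with a $C^2$ submersion $\pi:B\to\mathbb R^d$ such that $\ker D\pi\subset\mathcal C'$ and the following holds. If $h$ is the unstable leaf density relative to $\pi^*\mathrm{Leb}$, then $\log h\in W^{1,1}_{\rm loc}$ on almost every leaf, and its gradient along leaves belongs to $L^1(B,\mu)$.

The last three conditions include their stable versions. In these, $F$, $S^-$, $W^u$, $\mathcal C'$ are replaced by $F^{-1}$, $S^+$, $W^s$, $DF^N\mathcal C$.

**Theorem 1.** *Assume (Al), (Co), and either (Ex) or (Di). Then each connected component of $U$ lies, mod 0, in one Bernoulli component. Hence so does a neighbourhood of any $x$ with $F^lx\in U$ for some $l\in\mathbb Z$.*

No regularity is required of the singular sets of the iterates.

*Theorem 1 contains the theorem of [DM].* Condition L4 gives (Co). Condition L2 gives the inclusions in (Al) at every visit. By (1), the characteristic lines of $S^-_\infty$ in $U$ then have $Q>0$, while those of $S^+_\infty$ have $Q\le0$. So these hypersurfaces meet in an $\mathcal H$-null set, and (Al) holds.

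For almost every $y\in S^-$ and every $\alpha$, condition L3 provides $O$, $n$ and a cone field on $O\cup F^nO$ that is jointly invariant with $\mathcal C$. Its form $Q_O$ satisfies $Q_O(DF^nu)\ge\alpha^2|u|^2$ on the cones over $O$. Unstable vectors $u$ lie in these cones [DM, Lemma 2.6]. If $j>n$ and $DF^ju$ is based in $K$, joint invariance gives
$$\alpha^2|u|^2\le Q(DF^ju)\le C_K|DF^ju|^2 .$$
This is (Ex).

### 1.4. Billiards

A *cylinder* in a flat torus $\mathbb T^\nu$, $\nu\ge2$, is the image of a set $\mathcal K+L^\perp$. Here $L^\perp$ is spanned by lattice vectors, and distinct lattice translates of $\mathcal K+L^\perp$ are disjoint. The base $\mathcal K\subset L$ is a compact convex body whose boundary is $C^3$ with positive definite second fundamental form. We allow $L=\mathbb R^\nu$. We also allow $\dim L=1$, which gives flat walls.

A *cylindric billiard* is the billiard outside finitely many cylinders whose boundaries, the *walls*, are pairwise transverse. We assume that the number of collisions per unit time is bounded. This is clear for disjoint cylinders, and holds under the non-degeneracy condition of [BFK]. The horizon may be infinite.

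A collision point is *sufficient* if its nonsingular orbit contains a segment along which $Q=\langle\delta q,\delta v\rangle$ strictly increases on every nonzero tangent vector.

**Theorem 2.** *In a cylindric billiard, every sufficient point has a neighbourhood contained, mod 0, in one Bernoulli component of the collision map.*

**Theorem 3.** *Remove from $\mathbb T^\nu$, $\nu\ge2$, a nonempty finite family of disjoint convex scatterers with $C^3$ boundaries and positive definite second fundamental forms. Then the collision map is Bernoulli. In particular, the map and the flow are ergodic.*

We do not claim that the Ansatz can simply be deleted in the abstract setting, or for all semi-dispersing billiards.

The idea of the proof is that invariant sets have locally finite perimeter. We show that their boundaries lie on singular hypersurfaces, and then that alignment excludes those too.

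## 2. Local structure

Write $v=(v_1,v_2)\in\mathbb R^d\times\mathbb R^d$.

**Lemma 1.** *Each point of $U$ is the centre of arbitrarily small coordinate balls $B\Subset U$ on which the following hold, for some $\rho,\theta<1$ and $C>0$.*

*(a) $DF^N\mathcal C\subset\{|v_2|\le\rho|v_1|\}$ and $\mathcal C'\subset\{|v_1|\le\rho|v_2|\}$. Unstable leaves are tangent to the first cone and stable leaves to the second.*

*(b) Let a hyperplane have normal $\mathbf n$ and characteristic line $\ell$. If $\ell\subset DF^N\mathcal C$, then $|\mathbf n_1|<|\mathbf n_2|$. If $\ell\subset\mathcal C'$, then $|\mathbf n_2|<|\mathbf n_1|$.*

*(c) If $v$ is an unstable vector at $z\in B$ and $F^{-n}z$ is the $k$-th past visit to $B$, then $|DF^{-n}v|\le C\theta^k|v|$. The same holds for stable vectors in the future.*

*Proof.* In suitable bases adapted to the Lagrangian pairs, a strictly monotone symplectic map has the form $\left(\begin{smallmatrix}I&0\\P&I\end{smallmatrix}\right)\left(\begin{smallmatrix}I&R\\0&I\end{smallmatrix}\right)$ with $P,R>0$ [LW, §4]. A further change of adapted bases makes $P$ and $R$ diagonal, so the map splits into $d$ planar maps. In each plane, (1) lets us diagonalize $Q$ and $Q^-$ simultaneously. After rescaling, we get linear symplectic coordinates at the centre in which
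$$2Q=\sum_i(\rho_i^{-1}a_i^2-\rho_ib_i^2),\qquad 2Q^-=\sum_i(\rho_ia_i^2-\rho_i^{-1}b_i^2),\qquad 0<\rho_i<1 .$$
Take $\rho\in(\max\rho_i,1)$. Then (a) and (b) follow by continuity and (P1).

On $B$ we have $Q-Q^-\ge\kappa|v|^2$ for some $\kappa>0$. On unstable vectors $Q^-\ge0$, so $Q$ is comparable to $|v|^2$. It does not increase under backward returns, and it decreases by a fixed factor under returns taking at least $N$ steps. This gives (c). For stable vectors use $-Q^-$. ∎

Fix such a ball $B$, take the metric to be Euclidean on it, and let $B_0$ be the concentric ball of half the radius. Statements about unstable leaves below have stable versions with the same proofs.

Call a path $\gamma:[0,1)\to W^u$ of finite length $|\gamma|$ *escaping* if it has no limit in the leaf. Let $r^u(x)$ be the infimum of the lengths of escaping paths from $x$. This function is 1-Lipschitz along leaves. Define $r^s$ likewise.

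**Lemma 2.** *There is $\delta_0>0$ with the following property. Let $\gamma$ be a path in an unstable leaf, starting at $x\in B_0$, with $|\gamma|<\delta_0$.*

*(a) If $F^{-n}x$ is the $k$-th past visit to $B_0$, then $F^{-n}\gamma\subset B$ and $|F^{-n}\gamma|\le C\theta^k|\gamma|$.*

*(b) If $\gamma$ is escaping, its endpoint $w\in B$ belongs to $S^-_\infty$.*

*Proof.* By Lemma 1(c), the part of $F^{-n}\gamma$ before its first exit from $B$ has length at most $C\delta_0$. For small $\delta_0$ there is therefore no exit. This applies at each of the $k$ visits, and Lemma 1(c) gives (a).

For (b), move $x$ slightly in its leaf so that it is typical. By recurrence, there are arbitrarily large $n$ for which $F^{-n}x\in B_0$ and the inner radius of $V^u(F^{-n}x)$ is bounded below. By (a), for large such $n$ the path $F^{-n}\gamma$ converges inside that disc. If $w\notin S^-_\infty$, its limit is $F^{-n}w$. Applying $F^n$, we find that $\gamma$ converges in its leaf, a contradiction. ∎

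From now on $A$ is an $F^p$-invariant set, for some $p\ge1$, and $f=1_A$. By Hopf's argument and (P2), $f$ is almost everywhere constant on almost every stable or unstable leaf. We call this constant the *value* of the leaf. Put $L_0=2/(1-\rho)$.

**Lemma 3.** *Let $x,y\in B_0$ be sufficiently close points on an unstable and a stable leaf, respectively. If $r^u(x),r^s(y)>L_0|x-y|$, the two leaves have the same value.*

*Proof.* Put $t=|x-y|/(1-\rho)$. By lifting radial segments, we see that $W^u(x)$ contains a $\rho$-Lipschitz graph over the closed ball $\bar B(x_1,t)$. Likewise $W^s(y)$ contains one over $\bar B(y_2,t)$. The composition of the two graph maps is a contraction of $\bar B(x_1,t)$ into itself. So the leaves meet, and they do so transversally.

The rest is the usual absolute continuity argument. Choose a typical point $y'\in W^s(y)$. After forward iteration, we may assume that the intersection point lies in $V^s(y')$. We may also assume that $y'$ is a density point, in its unstable leaf, of a Pesin block. Stable holonomy then maps a positive-measure subset of $W^u(y')$ nonsingularly into $W^u(x)$. Almost every corresponding pair of points has equal values of $f$. Hence $W^u(x)$ has the value $f(y')$, which is the value of $W^s(y)$. ∎

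## 3. Short leaves

The counting argument in the next lemma comes from the classical tail bound [SC; LW, §13; DM, §4].

For compact $E\subset S^-$ and $J\ge0$, let $Y(E,J,\delta)$ be the set of $x\in B_0$ with an escaping unstable path of length less than $\delta$ that ends at $F^my$, for some $y\in E$ and $m\ge J$.

**Lemma 4.** *Suppose that, for some $a,r>0$, we have $\|D_zF^{-j}|_{T_zW^u}\|\le a$ whenever $z\in B$, $j\ge J$ and $F^{-j}z\in\mathcal N_r(E)$. Then*
$$\limsup_{\delta\to0}\delta^{-1}\mu(Y(E,J,\delta))\le Ca\,\mathcal H(E),$$
*where $C$ is independent of $E,J,a,r$.*

*Proof.* Take $x\in Y(E,J,\delta)$, with its path $\gamma$ and integer $m$. Let $j_0<\dots<j_k=m$ be the times in $[J,m]$ at which $x'=F^{-m}x$ visits $B_0$. By Lemma 2, the path $F^{j_0-m}\gamma$ lies in $B$ and has length less than $C\theta^k\delta$.

Follow $F^{-m}\gamma$ from its endpoint $y\in E$. While it stays in $\mathcal N_r(E)$, its length is less than $Ca\theta^k\delta$. For small $\delta$ it therefore never leaves, and
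$$x'\in\mathcal N_{Ca\theta^k\delta}(E).$$

For fixed $k$, the point $x$ is recovered from $x'$ as its $(k+1)$-st visit to $B_0$ at a time $\ge J$. This map is piecewise an iterate of $F$, so the image of a set has at most the measure of the set. Hence
$$\mu(Y(E,J,\delta))\le\sum_{k\ge0}\mu\big(\mathcal N_{Ca\theta^k\delta}(E)\big).$$
Finally, $\limsup_{t\to0}\mu(\mathcal N_t(E))/t\le C\mathcal H(E)$ by [LW, Proposition 7.4]. ∎

Let $S^\pm_{\rm reg}$ be the union of the interiors of the pieces of $S^\pm$. Put
$$\Sigma^u_m=F^mS^-_{\rm reg},\qquad \Sigma^s_m=F^{-m}S^+_{\rm reg}.$$
Each is an embedded hypersurface, being the diffeomorphic image of an open subset of one. Within each family the hypersurfaces are disjoint, since $m$ is the time at which the orbit first meets the singular set. We need no information about their closures.

**Proposition 5.** *Condition (Co) implies*
$$\mu\{x\in B_0:\min(r^u(x),r^s(x))<\delta\}=O(\delta).\tag{2}$$
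*If (Ex) also holds, then for every $\varepsilon>0$ there is a finite union $Z$ of compact subsets of the $\Sigma^u_m$ such that*
$$\limsup_{\delta\to0}\delta^{-1}\mu\{x\in B_0\setminus\mathcal N_\delta(Z):r^u(x)<\delta\}\le\varepsilon,\tag{3}$$
*and likewise for $r^s$ and the $\Sigma^s_m$.*

*Proof.* Lemmas 2(b) and 4, with $E=S^-$ and $J=0$, give (2).

Apply (Ex) with $K=\bar B$, and then Vitali's covering theorem. We obtain finitely many disjoint compact balls $K_i$ of $S^-_{\rm reg}$ with two properties. Each $K_i$ lies in a neighbourhood supplied by (Ex), with integer $n_i$. The complement $E$ in $S^-$ of their relative interiors has $\mathcal H(E)<\varepsilon$.

Put $Z=\bigcup_i\bigcup_{m\le n_i}F^mK_i$. The set in (3) is contained in
$$Y(E,0,\delta)\cup\bigcup_iY(K_i,n_i+1,\delta).$$
By Lemma 4, the upper limit in (3) is at most $C(\beta+\mathcal H(S^-))\varepsilon$. Rescale $\varepsilon$. ∎

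## 4. Boundaries of invariant sets

Assume (2). By Lemma 3, for small $w$ and almost every $x\in B_0\cap(B_0-w)$, the inequality $f(x)\ne f(x+w)$ forces $r^u(x)\le L_0|w|$ or $r^s(x+w)\le L_0|w|$. Therefore
$$\int_{B_0\cap(B_0-w)}|f(x+w)-f(x)|\,dx\le C|w|.$$
Thus **$A$ has locally finite perimeter in $U$**.

Let $\Gamma(A)$ be the set of $z\in U$ at which the rescaled sets $(A-z)/\delta$ converge locally in measure to a half-space. In a chart, let $\mathbf n(z)$ be the inner unit normal of that half-space. We use the following facts [AFP, Chapters 2–3].

- (De Giorgi, Federer.) The set $\Gamma(A)$ is covered, up to an $\mathcal H$-null set, by countably many $C^1$ hypersurfaces. In charts, $|Df|=\mathcal H|_{\Gamma(A)}$.
- If $\Sigma$ is a $C^1$ hypersurface, then $\mathbf n(z)\perp T_z\Sigma$ for $\mathcal H$-almost every $z\in\Gamma(A)\cap\Sigma$.
- If a Radon measure $\zeta$ has positive upper $(2d-1)$-density at every point of a Borel set $K$, and $|\zeta|(K)=0$, then $\mathcal H(K)=0$.

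**Proposition 6.** *Assume (2), and either (3) for both families of leaves or (Di). Then $\mathcal H$-almost every $z\in\Gamma(A)\cap B_0$ satisfies*
$$|\mathbf n_1|\ge|\mathbf n_2|\ \Rightarrow\ z\in S^-_\infty,\qquad |\mathbf n_2|\ge|\mathbf n_1|\ \Rightarrow\ z\in S^+_\infty .$$

By symmetry it suffices to prove the first implication.

### Proof under (3)

Suppose it fails. Then there is a compact set $K\subset(\Gamma(A)\cap B_0)\setminus S^-_\infty$ with $\mathcal H(K)>0$ on which $|\mathbf n_1|\ge|\mathbf n_2|$. By shrinking $K$ and using Egorov's theorem, we arrange that:

- $K$ lies in an embedded $C^1$ hypersurface $\Sigma$, with normal $\mathbf n$ along $K$;
- the convergence to half-spaces is uniform on $K$;
- either $K\cap S^+_\infty=\emptyset$, or $\Sigma=\Sigma^s_m$ for some $m$.

Put $\kappa=(1-\rho)/2$ and $\eta=\kappa/8$. Call a point *bad* if $r^u<10\delta$ there, or if it lies outside $\mathcal N_{\eta\delta}(\Sigma)$ and has $r^s<\eta\delta$.

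Every compact subset of a $\Sigma^u_j$ is at positive distance from $K$. Every compact subset of a $\Sigma^s_j$ either lies in $\Sigma$ or is at positive distance from $K$. Since $\varepsilon$ in (3) is arbitrary, the bad points in $\mathcal N_{10\delta}(K)$ have measure $o(\delta)$.

Since $\mathcal H(K)>0$, there are at least $\mathrm{const}\cdot\delta^{1-2d}$ disjoint balls of radius $10\delta$ centred on $K$. In one of them the bad points have measure $o(\delta^{2d})$. Move its centre to $0$ and rescale by $1/\delta$. In the rescaled ball, $f$ is the indicator of $\{\mathbf n\cdot x>0\}$ outside a set of measure $o(1)$. Also, $\Sigma$ is within $o(1)$ of $\mathbf n^\perp$ there.

Choose $x$ with $|x|<\kappa/2$ and $r^u(x)\ge10$, on an unstable leaf of value $1$. Lift to this leaf the horizontal unit segment in the direction $-\mathbf n_1$. The lift ends at a point $x'$ with $|x'|<2$, $r^u(x')>8$ and
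$$\mathbf n\cdot x'\le\kappa/2-(|\mathbf n_1|-\rho|\mathbf n_2|)\le-\kappa/2 .$$

For small $\delta$, the ball of radius $\eta/L_0$ about $x'$ lies in the negative half-space and misses $\mathcal N_\eta(\Sigma)$. Its radius is fixed. So it contains a point $y$ with $r^s(y)\ge\eta$ on a stable leaf of value $0$. This contradicts Lemma 3. ∎

### Proof under (Di)

Take $B$ small enough for (Di) to hold on it. For $e\in\mathbb Q^d\setminus\{0\}$, let $X$ be the vector field tangent to unstable leaves with $D\pi(X)=e$. It is bounded on $B_0$.

**Claim.** *There is a finite signed measure $\zeta_e$ on $B_0$, whose singular part is carried by $S^-_\infty$, such that*
$$\int f\,X\varphi\,d\mu=\int\varphi\,d\zeta_e\qquad(\varphi\in C^1_c(B_0)).$$

The maximal integral curves of $X$ in $B_0$, taken within leaves, are lifts of straight segments. Parametrize them by $t=\langle\pi,e\rangle/|e|^2$ and denote them $\gamma_\alpha:(a_\alpha,b_\alpha)\to B_0$. They form a measurable partition: a cross-section is obtained by choosing on each curve the first rational $t$ in a fixed enumeration.

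By (P2) and Fubini's theorem on leaves,
$$\mu|_{B_0}=\int(\gamma_\alpha)_*\big(h_\alpha(t)\,dt\big)\,d\lambda(\alpha),$$
where $h_\alpha$ is proportional to $h\circ\gamma_\alpha$. By (Di), almost every $h_\alpha$ is locally absolutely continuous, and
$$\iint|h_\alpha'|\,dt\,d\lambda=\int_{B_0}|X\log h|\,d\mu<\infty .$$
In particular $h_\alpha$ has limits at both ends.

Suppose the endpoint $\gamma_\alpha(b_\alpha)$ lies in $B_0$. Then the curve is escaping, since otherwise it could be continued. So the endpoint lies in $S^-_\infty$ by Lemma 2, and $r^u(\gamma_\alpha(t))\le C(b_\alpha-t)$. Fatou's lemma and (2) give
$$\int_{\{\gamma_\alpha(b_\alpha)\in B_0\}}h_\alpha(b_\alpha)\,d\lambda\le\liminf_{\delta\to0}\delta^{-1}\mu\{x\in B_0:r^u(x)\le C\delta\}<\infty .$$
The same holds at $a_\alpha$.

On almost every curve, $f$ equals a constant $f_\alpha$ almost everywhere. Integration by parts gives
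$$\int fX\varphi\,d\mu=\int f_\alpha\big[(\varphi\circ\gamma_\alpha)h_\alpha\big]_{a_\alpha}^{b_\alpha}\,d\lambda-\int\varphi f\,X\log h\,d\mu .$$
This proves the Claim.

Now let $z\in\Gamma(A)\cap B_0$ have $|\mathbf n_1|\ge|\mathbf n_2|$. Consider the right inverses $s$ of $D_z\pi$ with image in $\{|v_2|\le\rho|v_1|\}$. They form a compact convex set, because $|v_2|^2-\rho^2|v_1|^2$ is positive definite on $\ker D_z\pi$.

The image of each $s$ is the graph of a linear map of norm at most $\rho$, so it is not orthogonal to $\mathbf n$. The covectors $\mathbf n\cdot s$ therefore form a compact convex set missing $0$. By separation and compactness, there are a rational $e$ and $\kappa>0$ such that $\mathbf n\cdot X\ge\kappa$ near $z$.

Use orthogonal coordinates $(x',t)$ with $t=\mathbf n\cdot x$. Let $\chi(x)=a(x')b(t/\varepsilon)$, where $a,b\ge0$ are nonzero smooth bump functions, $b(0)=1$, and $b$ is nonincreasing on $t>0$. Fix $\varepsilon$ so small that, for all small $\delta$,
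$$\int_{t>0}X(z+\delta x)\cdot\nabla\chi(x)\,dx\le-\kappa\int a+C\varepsilon<0 .$$

Test the Claim with $\varphi(x)=\chi((x-z)/\delta)$. The rescaled $f$ converges to $1_{\{t>0\}}$, and $\mu$ has a positive continuous density. Hence $|\int\varphi\,d\zeta_e|\ge\mathrm{const}\cdot\delta^{2d-1}$ for small $\delta$. So $\zeta_e$ has positive upper density at $z$.

On the other hand, $\mu(\Gamma(A))=0$, so the Claim gives $|\zeta_e|(\Gamma(A)\setminus S^-_\infty)=0$. There are only countably many $e$. The density theorem finishes the proof. ∎

## 5. Proof of Theorem 1

By Proposition 5, Proposition 6 applies to $A$ and to all its iterates, in countably many balls covering $U$. So $\mathcal H$-almost every point of $\Gamma(A)$ belongs to $S^-_\infty\cup S^+_\infty$.

Suppose $\mathcal H(\Gamma(A)\cap F^mS^-)>0$. At almost every point $z=F^my$ of this set, the limiting half-space is bounded by $T_z(F^mS^-)$. On a subset of positive measure, (Al) holds with one and the same $k$.

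Local diffeomorphisms preserve convergence to half-spaces. Hence $z'=F^{k+N}y$ belongs to $\Gamma(F^{k+N-m}A)$, and its bounding hyperplane has characteristic line in $DF^N\mathcal C$. By Lemma 1(b) and Proposition 6, almost every such $z'$ lies in $S^+_\infty$. These points also lie in $U\cap S^-_\infty$, and they form a set of positive $\mathcal H$-measure. This contradicts (Al).

The same argument, with $z'=F^{-k}y$ and the cone $\mathcal C'$, excludes $\mathcal H(\Gamma(A)\cap F^{-m}S^+)>0$.

Thus $\mathcal H(\Gamma(A))=0$ and $Df=0$ on $U$. Let $U_0$ be a component of $U$. We have shown that, for every $p$, every $F^p$-invariant set contains $U_0$ or misses it, mod 0. With $p=1$, this places $U_0$ in one ergodic component. With $p$ as in (P3), it places $U_0$ in one Bernoulli component. ∎

**Remark 7.** Under (Di), compactness, regularity of $S^\pm$ and (Co) were used only to obtain (2) and the rectifiability of $S^\pm$. The conclusion therefore holds whenever $\mu$ is finite, $S^\pm$ are countably rectifiable, and the cone assumptions, (P1)–(P3), (Al), (2) and (Di) hold.

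## 6. Proof of Theorem 2

We verify the conditions of Remark 7.

### 6.1. Standard facts and alignment

Let $M$ be the set of outgoing, non-tangential unit vectors $(q,v)$ based on exactly one wall. Then $d=\nu-1$. Let $\mathbf n$ now denote the normal of the wall, and put $c=|\langle v,\mathbf n\rangle|$. The invariant measure is $d\mu=c\,dq\,dv$. The set $S^+$ (respectively $S^-$) consists of the points whose next (previous) collision is tangential or multiple.

Tangent vectors are represented by Jacobi fields $(\delta q,\delta v)\in v^\perp\times v^\perp$. In flight, $\delta q'=\delta v$ and $\delta v'=0$. At a collision with incoming velocity $v$,
$$\delta q^+=O\,\delta q^-,\qquad\delta v^+=O(\delta v^-+\Theta\,\delta q^-),$$
$$O=I-2\mathbf n\mathbf n^*,\qquad V=I+c^{-1}v\mathbf n^*,\qquad\Theta=2c\,V^*HV .$$
Here $H=K+\mathbf n\mathbf n^*$, where $K$ is the second fundamental form, extended by zero on $\mathbf n$. The added term does not affect $\Theta$, since $V$ projects onto $\mathbf n^\perp$.

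The matrix $H$ is a $C^1$ function of $q$. It is positive definite on the base space $L$ and vanishes on $L^\perp$. Also $\|\Theta\|\le C/c$. The form $Q=\langle\delta q,\delta v\rangle$ is nondecreasing in time, and $(|\delta q|^2)'=2Q$.

Let $U$ be the open set where $F^{-N}$ is defined and (1) holds. Every sufficient point has an iterate in such a set.

Facts (P1)–(P3) are known for semi-dispersing billiards [KS, SC, KSS, CH]. They involve neither the Ansatz nor the regularity of higher-order singularities. We also use the standard description of the leaves [SC]. Their tangent spaces are graphs $\delta v=P^u\delta q$ and $\delta v=-R^s\delta q$, with $P^u,R^s$ symmetric and nonnegative. If $\delta v=-R\,\delta q$ describes the Jacobi fields that focus after time $T$, then
$$\|R-R^s\|\le1/T.\tag{4}$$

The tangential vectors, and the vectors based on two walls, form manifolds of dimension $2d-1$. Following straight lines, we see that $S^\pm$ are covered by countably many $C^1$ images of these manifolds. So they are rectifiable.

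At the singular time, their tangent hyperplanes have the form $\langle\delta q,a\rangle=0$. Here $a\ne0$ is orthogonal to $v$ and to the wall, or to $v$ and to the intersection of the two walls. The characteristic line is spanned by $(0,a)$. It has $Q>0$ at all later times and $Q<0$ at all earlier times. This proves (Al), and also
$$\mathcal H(S^-_\infty\cap S^+_\infty)=0\quad\text{in }M.\tag{5}$$

Fix $B$ as in Lemma 1. Let $t_0>0$ be a lower bound for the flight preceding a point of $B$.

### 6.2. Proof of (2)

Suppose $x\in B_0$ has an escaping unstable path of length less than $\delta$, with endpoint $w$. By Lemma 2, the past trajectory of $w$ has a most recent singular collision, at a time $t_*$ and a point $q_*$ of a wall $\Pi$. Let $k$ be the number of visits of $x$ to $B_0$ during $(t_*,0)$.

Shift time by $O(\delta)$ on the trajectories of the path so that their variation is orthogonal to the velocity. Along unstable vectors $Q\ge0$, so $|\delta q|$ is nondecreasing. By Lemma 2, the positions of $x$ and $w$ are within
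$$\eta=C\theta^k\delta$$
of each other during $[t_*,t_*+t_0/2]$. Work in the universal cover, and let $r_*$ be the distance from $q_*$ to the other lifted cylinders.

*Case $r_*\le10\eta$.* The trajectory of $x$ spends time $\eta$ within $C\eta$ of two walls. By transversality, this region has Liouville volume $O(\eta^2)$.

*Case $r_*>10\eta$.* The singular collision is tangential. Choose a dyadic $r$ with $r\le\min(\sqrt\eta,r_*/10)<2r$, so that $r>\eta/2$. During $[t_*,t_*+r]$, the trajectory of $w$ is a segment tangent to $\Pi$. The trajectory of $x$ stays within $\eta+Cr^2\le C\eta$ of $\Pi$. It meets no other cylinder, and it meets $\Pi$ at most once.

So it contains a free segment of length $r/2$ within $C\eta$ of $\Pi$. On this segment the distance to $\Pi$ has bounded second derivative. Its first derivative is therefore $O(\eta/r+r)=O(\eta/r)$. Thus $x$ spends time $r/2$ in the region
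$$\operatorname{dist}(q,\Pi)\le C\eta,\qquad|\langle v,\nabla\operatorname{dist}(q,\Pi)\rangle|\le C\eta/r .$$
If $2r>\sqrt\eta$, this region has volume $O(\eta^{3/2})$. Otherwise $r_*<20r$, and we may add the condition that $q$ is within $Cr$ of another wall. The volume is then $O(\eta\cdot(\eta/r)\cdot r)=O(\eta^2)$.

By invariance of Liouville measure, the integral over $B_0$ of the time spent in a region during a given past excursion from $B_0$ is at most the volume of the region. Our time interval meets at most two excursions, determined by $k$. By Markov's inequality, the points $x$ with a given $k$ have measure at most
$$C\Big(\frac{\eta^2}{\eta}+\frac{\eta^{3/2}}{\sqrt\eta}+\sum_{r>\eta/2\text{ dyadic}}\frac{\eta^2}{r}\Big)\le C\theta^k\delta .$$
Sum over $k$. Stable leaves are treated in the same way with time reversed, in $F^{-N}B$, and then transported by $F^N$. This proves (2).

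### 6.3. Proof of (Di)

Take $\pi(q,v)=q$, in coordinates on the wall. Its fibres have $\delta q=0$, so they are tangent to $\mathcal C'$. The stable version is again the time-reversed argument in $F^{-N}B$, transported by $F^N$.

Let $z\in B$ lie on an unstable leaf, and put $z_k=F^kz$. Let $\partial$ denote differentiation along a unit unstable vector at $z$. Let $\delta q_k$ and $Q_k$ refer to its Jacobi field just after collision $k$.

Take $n\ge2$ with $z_{1-n}\in B$. Then the first and last flights between $z_{-n}$ and $z_0$ last at least $t_0$. Let $\Delta_n(z)$ be the absolute determinant of the map $\delta v_{-n}\mapsto\delta q_0$ on Jacobi fields with $\delta q_{-n}=0$. We will bound $\partial\log\Delta_n$ by an integrable function that does not depend on $n$.

**Step 1: a trace formula.** Let the flight, kick and reflection matrices
$$\begin{pmatrix}I&\tau I\\0&I\end{pmatrix},\qquad\begin{pmatrix}I&0\\\Theta&I\end{pmatrix},\qquad\begin{pmatrix}O&0\\0&O\end{pmatrix}$$
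act on all of $\mathbb R^\nu\times\mathbb R^\nu$. They respect the splitting $\mathbb Rv\oplus v^\perp$. The upper right block of their product has absolute determinant $T\Delta_n$, where $T$ is the total time.

At an intermediate moment, let $\delta v=P\delta q$ describe the fields that vanish at collision $-n$. Let $\delta v=-R\,\delta q$ describe those that vanish at collision $0$. Both $P$ and $R$ are positive definite. Put $G=(P+R)^{-1}$.

The upper right block factors as $Z\,(R\ \ I)\binom{I}{P}\,Y$ with $Y,Z$ invertible. Suppose a factor $\mathsf A$ of the product has $\partial\mathsf A=\mathsf A\mathfrak a$. By Jacobi's formula, it contributes $\operatorname{tr}\big[G\,(R\ \ I)\,\mathfrak a\binom{I}{P}\big]$ to $\partial\log(T\Delta_n)$. The three kinds of factor therefore contribute, respectively,
$$\partial\tau\cdot\operatorname{tr}(P^{-1}+R^{-1})^{-1},\qquad\operatorname{tr}(G\,\partial\Theta),\qquad2\operatorname{tr}(GR\,O\partial O).\tag{6}$$
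The last expression uses that $O\partial O$ is antisymmetric and that $PG=I-RG$. The first is constant along a flight.

**Step 2: an integrable bound for curvatures.** In a flight of length $s$, the norm $p=\|P\|$ becomes $p/(1+sp)$. This function of $p$ is increasing, subadditive, and at most $\min(p,1/s)$. At collision $i$ the norm grows by at most $C/c_i$. Hence, just before collision $k$,
$$\|P_k^-\|\le\frac1{t_0}+\sum_{t_k-t_0\le t_i<t_k}\min\Big(\frac C{c_i},\frac1{t_k-t_i}\Big),$$
where $t_i$ are the collision times.

Let $r_i$ be the distance from the $i$-th collision point to the other lifted cylinders. Both adjacent flights have length at least $r_i$. By transversality,
$$\mu\{\min(1/c,1/r)>\lambda\}\le C\lambda^{-2}\cdot\lambda^{-1}.$$
Let $N_0$ bound the number of collisions in time $t_0$, and put
$$b(z_k)=1+\sum_{|i-k|\le N_0}\min(1/c_i,1/r_i).$$
Then $b\in L^p(\mu)$ for all $p<3$, and
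$$\|P_k^-\|,\ \|P_k^{u,-}\|,\ \|R_k^+\|\le Cb(z_k).\tag{7}$$
The bound for $R$ is the same argument with time reversed.

Also $1/c\in L^p(\mu)$ for all $p<2$. Since $\frac13+\frac12<1$ and $\frac16+\frac34<1$, Hölder's inequality gives
$$\psi:=b\,c^{-1}+b^{1/2}c^{-3/2}\in L^1(\mu).$$

**Step 3: the individual terms.** Put $a_k=\|G|_{v^\perp}\|$ at collision $k$, with $a_{-n}=a_0=0$, and set
$$u_k=|\delta q_k|+\sqrt{(1+a_k)Q_k}.$$
We show that
$$|\partial\log\Delta_n|\le C\sum_{k=-n}^0u_k\,\psi(z_k).\tag{8}$$

Drop the index $k$, and let $v$ be the incoming velocity. The collision point moves by $\partial q=V\delta q^-$. We also have
$$\partial\mathbf n=K\partial q\in L,\qquad Q\ge2c\langle K\partial q,\partial q\rangle,\qquad \partial v=P^{u,-}\delta q^- .$$
Together with (7), these give
$$|\partial q|\le\frac uc,\qquad|\partial\mathbf n|\le C\sqrt{Q/c},\qquad|\partial v|\le C\sqrt{bQ},\qquad|\partial c|\le|\partial v|+|\partial\mathbf n|.\tag{9}$$

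*Flights.* We have $|\partial\tau_k|\le|\partial q_k|+|\partial q_{k+1}|$. The matrix $(P^{-1}+R^{-1})^{-1}$ is bounded by both $R_k^+$ and $P_{k+1}^-$. So each end of the flight contributes at most $Cub/c$. Since $T\ge t_0$, the same bounds control $\partial\log T$.

*Reflections.* On $\mathbb Rv$ we have $\|GR\|\le1$. On $v^\perp$ we have $\|GR\|\le C\sqrt{ab}$, because $\|G^{1/2}R^{1/2}\|\le1$. The contribution is at most $C(1+\sqrt{ab})\sqrt{Q/c}\le Cu\psi$.

*Kicks.* Differentiation gives $\partial V=c^{-1}\big(V\partial v\,\mathbf n^*+v\,\partial\mathbf n^*V\big)$. Therefore
$$\operatorname{tr}(G\partial\Theta)=\frac{\partial c}c\operatorname{tr}(G\Theta)+2c\operatorname{tr}(GV^*\partial H\,V)+\frac2c\langle G\Theta\,\partial v,\mathbf n\rangle+4\langle VGV^*Hv,\partial\mathbf n\rangle .$$
We have $0\le\Theta\le G^{-1}$, so $\operatorname{tr}(G\Theta)\le\nu$. The four terms are bounded as follows.

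1. The first is at most $\nu|\partial c|/c$.
2. The second is at most $C|\partial q|$, since $\pm\partial H\le C|\partial q|H$.
3. The third is at most $2c^{-1}a^{1/2}\|\Theta\|^{1/2}|\partial v|\le Cc^{-3/2}\sqrt{abQ}$.
4. The fourth is at most $C|\partial\mathbf n|/c$. Indeed $2cH^{1/2}VGV^*H^{1/2}\le I$, and $\partial\mathbf n$ lies in $L$, where $H$ is uniformly positive.

By (9), each is at most $Cu\psi$. This proves (8).

**Step 4: summation.** Let $j(k)$ be the number of $i\in(k,0]$ with $z_i\in B$. If $k\le-N$, let $k'$ be the first index in $[k+N,0]$ with $z_{k'}\in B$. Otherwise put $k'=0$. Let $s$ be the time between collisions $k$ and $k'$.

In the first case, the fields describing $R$ have $Q\le0$ at $z_{k'}$. By (1), $R$ is then uniformly positive on $v^\perp$ at $z_{k'-N}$. In the second case, $R^{-1}=0$ at collision $0$. Going backward, $\|(R|_{v^\perp})^{-1}\|$ grows at rate one in flight and does not grow at collisions. In both cases $a_k\le s+C$.

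Monotonicity of $Q$ and the identity $(|\delta q|^2)'=2Q$ give
$$2sQ_k\le|\delta q_{k'}|^2,\qquad Q_k\le Q_{k'},\qquad|\delta q_k|\le|\delta q_{k'}| .$$
At most $N$ visits to $B$ occur in $(k,k']$. Lemma 1(c) therefore gives $u_k\le C\theta^{j(k)}$. Hence
$$|\partial\log\Delta_n(z)|\le g(z):=C\sum_{k\le0}\theta^{j(k)}\psi(z_k).\tag{10}$$
The indices with a given value of $j(k)$ lie in one excursion from $B$. By Kac's formula,
$$\int_Bg\,d\mu\le C\sum_{j\ge0}\theta^j\int_M\psi\,d\mu<\infty .$$

**Step 5: the leaf density.** We may take $h$ relative to the area of the wall, since this changes it only by a positive $C^1$ factor.

Let $Y_n$ be the map $\delta q_{-n}\mapsto\delta q_0$ on unstable vectors. At collision $-n$, split a vector $(0,\delta v)$ along the graphs of $P^u$ and $-R$. This gives $\Delta_n=|\det Y_n|/\det(P^u+R)$, with determinants taken on $v^\perp$. The unstable Jacobian relative to wall area is $|\det Y_n|\,c_{-n}/c_0$. By invariance of $\mu$,
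$$\frac{h(z)\Delta_n(z)}{c(z)}=\mathrm{const}\cdot\frac{h}{c\,\det(P^u+R)}(z_{-n}),\tag{11}$$
where the constant depends only on $n$ and the leaf.

We remove the right side by a Livšic-type recurrence argument. Normalize $h$ on the atoms of $\xi$. By Lusin's theorem, we can exhaust $F^{-1}B$, mod 0, by increasing compact sets $K_i$ on which:

- $h$, $P^u$ and $R^s$ are continuous;
- $h$ and $P^u+R^s$ are positive;
- the atom of each point contains a leaf ball of fixed radius about it.

By Birkhoff's theorem, almost every point of $B_0$ visits $F^{-1}B_0$ with positive frequency in the past. Its frequency of visits to $F^{-1}B\setminus K_i$ tends to $0$ as $i\to\infty$.

Let $x,y\in B_0$ be typical points joined by a short path $\gamma$ in a leaf. For some $i$, there are infinitely many $n$ with $F^{1-n}x\in B_0$ and $F^{-n}x,F^{-n}y\in K_i$. By Lemma 2, for these $n$ we have $F^{1-n}\gamma\subset B$, and the leaf distance between $F^{-n}x$ and $F^{-n}y$ tends to zero. In particular, the two points eventually lie in the same atom.

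By (4) and continuity on $K_i$, the ratio of the right sides of (11) at $x$ and $y$ tends to $1$ along these $n$. Integrating (10), we obtain
$$\big|\log(h/c)(x)-\log(h/c)(y)\big|\le\int_\gamma g$$
for almost every nearby pair, where $\gamma$ is the lift of the straight segment from $\pi x$ to $\pi y$.

By (P2), $g$ is locally integrable on almost every leaf. Taking difference quotients shows that $\log(h/c)\in W^{1,1}_{\rm loc}$ on almost every leaf, with gradient at most $Cg$. Since $c$ is $C^1$ and bounded below on $B$, condition (Di) holds on $B_0$.

Remark 7 now gives Theorem 2. ∎

## 7. Proof of Theorem 3

Here $\Theta>0$ on $v^\perp$, so one flight followed by one collision strictly increases $Q$. Every point outside $S^+\cap S^-$ is therefore sufficient.

By (5), the closed set $S^+\cap S^-$ is $\mathcal H$-null. So it does not disconnect the connected manifold $M_i$ of outgoing vectors on scatterer $i$. By Theorem 2, each $M_i$ lies in one Bernoulli component $E_i$. If a regular flight joins scatterers $i$ and $j$, then $FE_i=E_j$. Reversing the flight gives $FE_j=E_i$.

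Almost every straight line is dense in the torus and tangent to no scatterer. Consecutive scatterers along such a line are joined by regular flights. Thus any two scatterers are connected by a chain of regular flights.

The lines tangent to a lifted scatterer form a hypersurface in the space of lines. Two such hypersurfaces are transverse, because their characteristic Jacobi fields vanish at different points of the line. Hence almost every line tangent to scatterer $j$ is dense and has no other tangency.

Let $i$ and $k$ be the scatterers that such a line meets just before and just after its tangency. Small perturbations give a regular flight $i\to k$, and also regular flights $i\to j\to k$. Therefore
$$E_j=FE_i=E_k=FE_j .$$
So $E_j$ is invariant. By connectivity it equals every $E_i$, and hence it has full measure. Thus $F$ is Bernoulli. The flow is a suspension over $F$, so it is ergodic. ∎
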